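\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\PR}{{\bf Prob}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\hcal}{\mathcal H}
\newcommand{\ucal}{\mathcal U}
\newcommand{\bs}{{\mathbf s}}
\newcommand{\bg}{{\mathbf g}}
\newcommand{\bi}{{\mathbf i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\phi}{\varphi}
\newtheorem{theo}{{\sc Theorem}}
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\title[Large deviations of zero currents]{Large deviations of zero currents of random holomorphic sections in all dimensions}
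\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a large deviation principle with speed $N^{n+1}$ for the zero divisor of a Gaussian section of $L^N$, where $L$ is a big line bundle on a compact K\"ahler manifold of dimension $n$. The rate function is given by the Monge--Amp\`ere energy. The only hypothesis on the ensemble is equivalent to the law of large numbers for the potentials. For ample $L$, the common zeros of $k\le n$ independent sections concentrate with the same speed, which is optimal. On $\CP^n$ we prove an explicit large deviations upper bound in every codimension, and identify a class of currents at which it is exact.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

This article concerns the large deviations of the normalized zero current
$$Z_s=\frac1N\,[s=0]$$
of a random holomorphic section $s$ of the $N$th power of a line bundle $L\to X$, and of the current $Z_\bs=Z_{s_1}\wedge\dots\wedge Z_{s_k}$ of common zeros of independent sections $\bs=(s_1,\dots,s_k)$. For $X=\CP^1$, Zeitouni and Zelditch \cite{ZZ} proved a large deviation principle (LDP) with speed $N^2$. They assumed that the measure defining the ensemble is Bernstein--Markov and that its support is regular. They asked for an extension to higher dimensions, either for one section or for a full system, and noted that their method, based on the joint density of the zeros, does not appear to provide one. The question reappears as Problem 4.13 of \cite{MV}. We answer it completely for one section, and in part for systems.

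In dimension one, the theorem of \cite{ZZ} has been extended to higher genus \cite{Z2} and to other laws of the coefficients \cite{FZ,Bu,BuZ}, and placed in a general theory of Gibbs measures \cite{Ga}. In higher dimensions, the closest result is that of Shiffman, Zelditch and Zrebiec \cite{SZZ}. For one section and a smooth positive metric, they obtained deviation bounds $e^{-\delta N^{n+1}}$, without a rate function. For $k\geq2$ there is a central limit theorem \cite{Guo}, but the best deviation bounds known to us are of the form $e^{-\delta N}$ and go back to Dinh and Sibony \cite{DS}. Berman's LDP \cite{Ber} holds in all dimensions, but concerns determinantal processes and not zeros.

We first fix the notation. Let $X$ be a compact connected K\"ahler manifold of dimension $n$, and let $L$ be a big line bundle with a smooth metric $h$ of curvature $\omega$. Let $Q\in C(X)$, and let $\nu$ be a probability measure whose support $K$ is not pluripolar. The norm
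$$\|s\|^2=\int_K|s|^2_{h^N}e^{-NQ}\,d\nu$$
determines a standard complex Gaussian measure $\PR_N$ on $H^0(X,L^N)$. We use the same symbol for its powers. We put $d_N=\dim H^0(X,L^N)$, so that $Nd_N\sim \vol(L)N^{n+1}/n!$.

Let $\PSH$ be the space of $\omega$-plurisubharmonic (psh) functions with the $L^1$ topology. Write $\omega_u=\omega+dd^cu$, where $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The potential of a section and the equilibrium potential are
$$u_s=\frac1N\log|s|^2_{h^N},\qquad V=\big(\sup\{u\in\PSH: u\le Q\text{ on }K\}\big)^*,$$
and $Z_s=\omega_{u_s}$. We denote by $E$ the Monge--Amp\`ere energy (\S\ref{ENERGY}). We shall use the balls
$$B_N(\nu)=\{s:\|s\|\le1\},\qquad B_N(f)=\{s:u_s\le f\text{ on }X\},\quad f\in C(X).$$
Our hypothesis is the following weak Bernstein--Markov condition:
\begin{equation}\label{WBM}
\text{\it for every continuous $f>V$,\quad $B_N(\nu)\subset B_N(f)$ for all large $N$.}
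\end{equation}
The usual Bernstein--Markov inequality implies \eqref{WBM}. Indeed, for $s\in B_N(\nu)$ and $N$ large it gives $u_s\le Q+\epsilon$ on $K$, hence $u_s\le V+\epsilon$ on $X$.

\subsection{Statement of results}

Put $J(u)=E(V)-E(u)$ if $u\le V$, and $J(u)=+\infty$ for all other $u\in\PSH$. Let $\sup_X(u-V)$ denote the least constant $c$ such that $u\le V+c$.

\begin{theo}\label{T1}
The following are equivalent:
\begin{enumerate}
\item[(i)] condition \eqref{WBM} holds;
\item[(ii)] $u_s\to V$ in $L^1(X)$, in probability;
\item[(iii)] the laws of $u_s$ satisfy an LDP on $\PSH$ with speed $Nd_N$ and good rate function $J$.
\end{enumerate}
When they hold, the laws of $Z_s$ satisfy an LDP on the space of closed positive currents in $c_1(L)$, with speed $Nd_N$ and convex good rate function
\begin{equation}\label{RATE}
I(\omega_u)=E(V)-E(u)+\sup_X(u-V).
\end{equation}
The only zero of $I$ is the equilibrium current $\omega_V$.
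\end{theo}

On $\CP^1$, $E(u)$ is half the Green's energy of $\omega_u$, up to an additive constant, when $\int u\,\omega=0$. If $K$ is non-thin at all its points, then $V\le Q$ on $K$, and $\sup_X(u-V)=\sup_K(u-Q)$. Thus \eqref{RATE} reduces to the rate function of \cite{ZZ}.

For common zeros we assume that $L$ is ample. Changing $h$ and $Q$ together, we may then assume that $\omega>0$. By Bertini's theorem, $Z_\bs$ is almost surely well defined for large $N$. Spaces of currents carry the weak topology.

\begin{theo}\label{T2}
Let $L$ be ample, let $1\le k\le n$, and assume \eqref{WBM}.
\begin{enumerate}
\item[(a)] For every neighborhood $\ucal$ of $\omega_V^k$ there is $\delta>0$ such that
$$\PR_N(Z_\bs\notin\ucal)\le e^{-\delta N^{n+1}}\quad\text{for all large }N.$$
\item[(b)] Let $\phi_1,\dots,\phi_k\in\PSH$ be continuous, with $\phi_j\le Q$ on $K$. For every neighborhood $\ucal$ of $\omega_{\phi_1}\wedge\dots\wedge\omega_{\phi_k}$,
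$$\liminf_{N\to\infty}\frac1{Nd_N}\log\PR_N(Z_\bs\in\ucal)\ge-\sum_{j=1}^k\big(E(V)-E(\phi_j)\big).$$
\end{enumerate}
In particular, the speed in {\rm (a)} is optimal.
\end{theo}

For polynomials we can make the upper bound explicit. Let $X=\CP^n$ and $L=\mathcal O(1)$, with the Fubini--Study metric, and put $l=n-k+1$. Let $\hcal$ be the set of smooth $\psi$ with $\omega_\psi>0$. Let $\la u_0,\dots,u_n\ra$ be the mixed energy (\S\ref{MIXED}), in which $u^{[k]}$ stands for $u$ repeated $k$ times. For a closed positive $(k,k)$ current $S$ of mass one, define
$$\Lambda(S,\psi)=\sum_{j=0}^{n-k}\int\psi\;\omega_\psi^j\wedge\omega^{n-k-j}\wedge S$$
and
\begin{equation}\label{IK}
\begin{split}
I_k(S)=kE(V)&+\sup_{\psi\in\hcal}\big\{lE(\psi)-\Lambda(S,\psi)\big\}\\
&+\sup_{\chi\in\hcal}\big\{\Lambda(S,\chi)-\la V^{[k]},\chi^{[l]}\ra\big\}.
\end{split}
\end{equation}
This function is convex and lower semicontinuous. It is nonnegative, as one sees by letting $\psi=\chi$ decrease to $V$. The two suprema generalize the energy term and the supremum term of \cite{ZZ}.

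\begin{theo}\label{T3}
Let $X=\CP^n$, let $1\le k\le n$, and assume \eqref{WBM}.
\begin{enumerate}
\item[(a)] For every closed set $F$ of currents,
$$\limsup_{N\to\infty}\frac1{Nd_N}\log\PR_N(Z_\bs\in F)\le-\inf_FI_k.$$
\item[(b)] Let $\phi\in\PSH$ be continuous, with $\phi\le Q$ on $K$. Suppose that $\phi=V$ on some projective subspace of dimension $k-1$. Then $I_k(\omega_\phi^k)=kI(\omega_\phi)$, and
$$\inf_{\ucal}\,\lim_{N\to\infty}\frac1{Nd_N}\log\PR_N(Z_\bs\in\ucal)=-kI(\omega_\phi).$$
Here $\ucal$ runs over the neighborhoods of $\omega_\phi^k$, and $\lim$ may be read as either $\liminf$ or $\limsup$.
\end{enumerate}
\end{theo}

\subsection{Examples}\label{EXAMPLES}

Theorem \ref{T1} goes beyond \cite{ZZ} even on $\CP^1$. Use the norm $\int|p|^2d\nu$ on polynomials, where $\nu$ is half the Haar measure of $S^1$ plus atoms at the points $2+1/j$, with masses proportional to $e^{-j^2}$. Countable sets are polar, so $V$ is the equilibrium potential of $S^1$. Condition \eqref{WBM} holds because $\nu$ dominates a multiple of Haar measure. However, $K$ is thin at $2$. The Bernstein--Markov inequality also fails: if $m=\lceil N^{2/3}\rceil$ and $p=z^{N-m}\prod_{j\le m}(z-2-1/j)$, then $\|p\|\le e^{o(N)}$, while $|p(2)|=2^{N-o(N)}$.

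Next consider $SU(n+1)$ polynomials, for which $V=0$, and let $k=n\ge2$. Write $z=(z_0,z')$ and
$$\phi_r=\log\frac{\max(r^2|z_0|^2,|z'|^2)}{\max(1,r^2)\,|z|^2}.$$
Then $\sup\phi_r=0$, and $\omega_{\phi_r}^n$ is the uniform measure on the sphere of radius $r$ in $\C^n$. If $r\le1$, then $\phi_r$ vanishes on the hyperplane $z_0=0$. By Theorem \ref{T3}(b), the exact rate at which the $N^n$ zeros gather on this sphere is $-nE(\phi_r)$.

If $r>1$, the measure $\omega_{\phi_r}\wedge\omega_{\phi_1}^{n-1}$ is $U(n)$-invariant and vanishes off the same sphere, so it equals $\omega_{\phi_r}^n$. Since $\phi_1\ge\phi_r$ and $\phi_1\ne\phi_r$, Theorem \ref{T2}(b) shows that the rate is at most
$$-E(\phi_r)-(n-1)E(\phi_1)<nI(\omega_{\phi_r}).$$
Thus the natural guess that $Z_\bs$ has rate function $\omega_\phi^k\mapsto kI(\omega_\phi)$ is false, and the contact hypothesis in Theorem \ref{T3}(b) cannot be dropped.

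\subsection{An application: hole probabilities}

By Theorem \ref{T2}(a), an open set charged by $\omega_V^k$ contains no common zero with probability at most $e^{-\delta N^{n+1}}$. For Kac systems we can find an exact constant. The case $n=1$ of the upper bound below is in \cite{ZZ}.

\begin{cor}
Let $s_1,\dots,s_n$ be polynomials of degree $N$ on $\C^n$ with independent standard complex Gaussian coefficients, and let $0<r<1$. Let $p_N$ be the probability that all their common zeros lie in the closed polydisc of radius $r$. Then
$$\lim_{N\to\infty}\frac{\log p_N}{N^{n+1}}=\frac{2n}{(n+1)!}\,\log r.$$
\end{cor}

\begin{proof}
Put
\begin{equation}\label{TAU}
\tau_j=\log\frac{|z_j|^2}{|z|^2},\qquad\tau=\max_{0\le j\le n}\tau_j .
\end{equation}
Here $\nu=\omega_\tau^n$ is Haar measure on the unit torus, $Q=V=\tau$, and \eqref{WBM} follows from the Schwarz inequality. Let $\psi_r=\max(\tau_0+\log r^2,\tau_1,\dots,\tau_n)$. The map $s\mapsto s(rz_0,z')$ takes $B_N(\tau)$ onto $B_N(\psi_r)$ and multiplies volumes by $r^{2Nd_N/(n+1)}$. So \eqref{BB} below gives $E(\psi_r)-E(\tau)=\frac{2}{n+1}\log r$.

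In \eqref{IK}, let $\psi\downarrow\psi_r$ and $\chi\downarrow\tau_0$. On the polydisc $\psi_r-\tau_0=\log r^2$, and $\la\tau^{[n]},\tau_0\ra=(n+1)E(\tau)$ by \eqref{SLOT} below. Hence every $\mu$ carried by the polydisc satisfies
$$I_n(\mu)\ge E(\psi_r)-E(\tau)-\log r^2=-\frac{2n}{n+1}\log r.$$
Theorem \ref{T3}(a) gives the upper bound.

For the lower bound, write $s_j=\sum_{|a|=N}c_{j,a}z^a$. Require that the coefficient of $z_j^N$ in $s_j$ have modulus in $[1,2]$, and that $|c_{j,a}|\le r^{a_0}/d_N$ for all the others. This event has probability at least $r^{2nNd_N/(n+1)}e^{-O(d_N\log N)}$. At a point outside the polydisc, some $j\ge1$ has $|z_j|=\max(r|z_0|,|z_1|,\dots,|z_n|)$, and then $s_j(z)\neq0$ on this event.
\end{proof}

\subsection{Discussion of the proof}

As suggested at the end of the introduction of \cite{ZZ}, we work with potentials. A neighborhood of $u$ in $\PSH$ behaves like the one-sided ball $\{u_s\le u\}$, whose volume is known from Berman and Boucksom \cite{BB}. Almost all of that volume comes from sections with $u_s$ close to $u$, because $E$ is strictly increasing. This gives Theorem \ref{T1}.

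That argument does not control common zeros, since wedge products are not continuous in the $L^1$ topology. They are controlled instead by the mixed energy of the $u_{s_j}$, which on $\CP^n$ is the logarithm of the resultant. The resultant has degree $N^n$ in each section, so general small ball estimates for polynomials give only the speed $N$. The main new point is that it has finite negative moments of an order independent of $N$ (Proposition \ref{MOMENT}). We find a vertex of its Newton polytope whose exponents are all at most $n!$, and compare the resultant with that monomial by Berndtsson's theorem \cite{Bn}.

The use of this theorem to obtain monotonicity along a degeneration is borrowed from Berndtsson and Lempert \cite{BL}. It is a quantitative counterpart of the semicontinuity of singularity exponents \cite{DK}. The vertices of the resultant polytope are described in general in \cite{GKZ,St}, and the relation between resultants and energies is familiar from the theory of heights \cite{BGS}. We prove the special cases that we need.

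\subsection{Generalizations}

We do not prove a full LDP for $2\le k\le n$. Our results determine its speed and bound its rate function from both sides, but we have shown the bounds to agree only at the currents of Theorem \ref{T3}(b). By \S\ref{EXAMPLES}, the general answer must allow the sections to have different potentials. We also do not know whether Theorem \ref{T3} extends to every polarized manifold. Non-Gaussian coefficients are discussed in \S\ref{NORMALIZING}.

\section{Background}

\subsection{Potentials and energy}\label{ENERGY}

The sets $\{u\in\PSH:|\sup_Xu|\le R\}$ are compact. By Hartogs' lemma, $u\mapsto\sup_X(u-f)$ is continuous on $\PSH$ for each $f\in C(X)$; see \cite{GZ}. Let $Pf$ be the largest element of $\PSH$ below $f$. If continuous functions $f_j$ decrease to $u\in\PSH$, then $Pf_j\downarrow u$.

For $u$ with minimal singularities, the Monge--Amp\`ere energy is
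$$E(u)=\frac1{(n+1)\vol(L)}\sum_{j=0}^n\int(u-P0)\,\omega_u^j\wedge\omega_{P0}^{n-j},$$
where the products are non-pluripolar. It extends to $\PSH$, with values in $[-\infty,\infty)$, by decreasing limits. It is nondecreasing, concave, upper semicontinuous and continuous along decreasing sequences, and $E(u+c)=E(u)+c$ \cite{BEGZ,BBGZ}. In particular $E(u)\le\sup_Xu$. The function $V$ has minimal singularities, so $E(V)$ is finite. We also need strict monotonicity:
\begin{equation}\label{STRICT}
v\le u,\quad E(v)=E(u)>-\infty\quad\Longrightarrow\quad v=u.
\end{equation}
Indeed, for $v\le u$ of finite energy, $E(u)-E(v)$ is their distance in the metric $d_1$ of \cite{DDL}.

\subsection{Volumes of balls of sections}

Let $\vol$ be Lebesgue measure on $H^0(X,L^N)$, normalized by $\vol B_N(0)=1$. Put $B_N^K=\{s:u_s\le Q\text{ on }K\}$. Theorem A of \cite{BB}, which requires no regularity of $K$, gives for every $f\in C(X)$
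\begin{equation}\label{BB}
\frac{\log\vol B_N(f)}{Nd_N}\to E(Pf),\qquad\frac{\log\vol B_N^K}{Nd_N}\to E(V).
\end{equation}

\subsection{The mixed energy}\label{MIXED}

In this subsection $\omega>0$. We put $\mathsf v=\int\omega^n$, and $\hcal$ is again the set of smooth $\psi$ with $\omega_\psi>0$. Every element of $\PSH$ is a decreasing limit of elements of $\hcal$ \cite{BK}. By Dini's theorem, a continuous element is also a uniform limit of elements of $\hcal$ lying below it. For $u_j\in\hcal$ define
$$\la u_0,\dots,u_n\ra=\frac1{\mathsf v}\sum_{j=0}^n\int u_j\;\omega_{u_0}\wedge\dots\wedge\omega_{u_{j-1}}\wedge\omega^{n-j}.$$
Integration by parts shows that this is symmetric, and that
\begin{equation}\label{SLOT}
\la u_0,u_1,\dots,u_n\ra=\la0,u_1,\dots,u_n\ra+\frac1{\mathsf v}\int u_0\;\omega_{u_1}\wedge\dots\wedge\omega_{u_n}.
\end{equation}
Extend the pairing to $\PSH^{n+1}$ by taking the infimum over all majorants in $\hcal$. By Dini's theorem the extension is continuous along decreasing sequences. It is therefore symmetric, nondecreasing and affine in each variable, with values in $[-\infty,\infty)$. Adding a constant to one variable adds that constant to the pairing, and $\la u^{[n+1]}\ra=(n+1)E(u)$. We abbreviate
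$$H(u_1,\dots,u_k)=\la u_1,\dots,u_k,0,\dots,0\ra.$$

Suppose that each of $u_1,\dots,u_k$ is either bounded or the potential of a section, and that these sections intersect properly. Then $\omega_{u_1}\wedge\dots\wedge\omega_{u_k}$ is well defined, and it is the weak limit of the corresponding products for any decreasing approximations \cite[Ch.~III, \S\S3--4]{Dem}. Thus \eqref{SLOT} holds for such $u_1,\dots,u_n$ and any $u_0\in\PSH$. For bounded functions, the pairing is also continuous along sequences that increase almost everywhere \cite{BT}.

Finally, for fixed $\bg=(g_1,\dots,g_n)\in\PSH^n$, the function $s\mapsto\la u_s,\bg\ra$ is psh or identically $-\infty$ on $H^0(X,L^N)$. This follows from \eqref{SLOT} for smooth $\bg$, and then by decreasing limits.

\subsection{Berndtsson's theorem}

\begin{lem}\label{BERN}
Let $\Psi(\lambda,c)$ be psh on $\C\times\C^d$ and invariant under $c\mapsto e^{i\theta}c$. Let $c$ be a standard complex Gaussian vector, and suppose that the law of $\Psi(\lambda,c)$ depends only on $|\lambda|$. Then
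$$\E\,e^{-\Psi(1,c)}\le\E\,e^{-\Psi(0,c)}.$$
\end{lem}

\begin{proof}
By truncation and monotone convergence, we may assume that $\Psi$ is bounded below. Let $K_\lambda$ be the Bergman kernel of $\C^d$ with weight $e^{-\Psi(\lambda,c)-|c|^2}$. By \cite[Theorem 1.1]{Bn}, $\log K_\lambda(0,0)$ is subharmonic in $\lambda$. Circular invariance gives $K_\lambda(0,0)^{-1}=\pi^d\,\E\,e^{-\Psi(\lambda,c)}$. A radial subharmonic function is no larger at $0$ than at $1$.
\end{proof}

\section{Large deviations for divisors: Proof of Theorem \ref{T1}}

\subsection{The rate function}

\begin{lem}\label{COMPACT}
Let $F\subset\PSH$ be closed, and let continuous functions $f_j$ decrease to $w\in\PSH$. Then
$$\sup\{E(v):v\in F,\ v\le f_j\}\ \downarrow\ \sup\{E(v):v\in F,\ v\le w\},$$
and the last supremum is attained if it is finite.
\end{lem}

\begin{proof}
Let $e$ be the limit of the left side. It is at least the right side, so we may suppose that $e>-\infty$. Choose $v_j\in F$ with $v_j\le f_j$ and $E(v_j)\to e$. Since $E(v_j)\le\sup v_j\le\sup f_1$, a subsequence converges to some $v\in F$. Then $v\le f_j$ for all $j$, so $v\le w$. Upper semicontinuity gives $E(v)\ge e$.
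\end{proof}

In the same way, the sets $\{u\le V,\ E(u)\ge-C\}$ are compact, so $J$ is a good rate function. By \eqref{STRICT} its only zero is $V$.

\subsection{The normalizing constant}\label{NORMALIZING}

\begin{lem}\label{DENSITY}
Assume \eqref{WBM}. Then $\log\vol B_N(\nu)=Nd_N(E(V)+o(1))$. Uniformly over Borel sets $A$,
$$\PR_N(A)\le e^{-Nd_N(E(V)+o(1))}\vol(A),$$
and the reverse inequality holds for $A\subset B_N(\nu)$. Moreover, for every continuous $f>V$,
\begin{equation}\label{TAIL}
\frac1{Nd_N}\log\PR_N\big(s\notin B_N(f)\big)\to-\infty.
\end{equation}
\end{lem}

\begin{proof}
We have $B_N^K\subset B_N(\nu)\subset B_N(f)$ for large $N$. Apply \eqref{BB} and let $f\downarrow V$ to get the first assertion. The density of $\PR_N$ with respect to $\vol$ is $e^{-\|s\|^2}/(d_N!\,\vol B_N(\nu))$, and $\log d_N!=o(Nd_N)$. This gives the two inequalities.

Since $V$ is upper semicontinuous, $f-\epsilon>V$ for some $\epsilon>0$. By \eqref{WBM}, if $N$ is large and $s\notin B_N(f)$, then $\|s\|^2>e^{\epsilon N}$. That event has probability at most $2^{d_N}\exp(-e^{\epsilon N}/2)$.
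\end{proof}

\begin{rem}
The two LDPs of Theorem \ref{T1}, and Theorems \ref{T2}(b) and \ref{T3}, use the law of $s$ only through this lemma. They therefore hold, under \eqref{WBM}, for i.i.d.\ coefficients $\xi$ in any orthonormal basis, provided that $\xi$ has a bounded density which is bounded below on the unit disc, and that $(\log t)^{-n-1}\log\PR(|\xi|>t)\to-\infty$.
\end{rem}

\subsection{Proof of the upper bound}

\begin{lem}\label{VOLUB}
If $F\subset\PSH$ is closed and uniformly bounded above, then
$$\limsup_{N\to\infty}\frac1{Nd_N}\log\vol\{s:u_s\in F\}\le\sup_FE.$$
\end{lem}

\begin{proof}
Fix a real number $t>\sup_FE$. The sections with $u_s\le t$ have volume $e^{Nd_Nt}$, so we may replace $F$ by the compact set $F\cap\{\sup_Xu\ge t\}$. Each $u\in F$ has a continuous majorant $f>u$ with $E(Pf)<t$. The set $\{v\in\PSH:v<f\}$ is an open neighborhood of $u$. Finitely many such sets cover $F$, and \eqref{BB} applies to each of them.
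\end{proof}

Assume \eqref{WBM}, and let $F\subset\PSH$ be any closed set. By Lemmas \ref{DENSITY} and \ref{VOLUB}, for every continuous $f>V$,
$$\limsup_{N\to\infty}\frac1{Nd_N}\log\PR_N(u_s\in F)\le\sup\{E(v):v\in F,\ v\le f\}-E(V).$$
As $f\downarrow V$, the right side tends to $-\inf_FJ$ by Lemma \ref{COMPACT}.

\subsection{Proof of the lower bound}

We use a standard inequality for symmetric convex bodies $A,A'\subset B$ in $\C^d$:
\begin{equation}\label{CONVEX}
\vol(A)\vol(A')\le16^d\,\vol(B)\vol(A\cap A').
\end{equation}
To prove it, write the left side as $\int_{2B}\vol(A\cap(x-A'))\,dx$. If $y\in A\cap(x-A')$, then translation by $-y$ maps this intersection into $2(A\cap A')$.

Let $u\le V$ have finite energy, and let $\ucal$ be an open neighborhood of $u$. Choose continuous functions $f_j\downarrow V$ with $f_j>V$, and $g_j\downarrow u$ with $g_j\le f_j$. Apply Lemma \ref{COMPACT} to $F=\PSH\setminus\ucal$ and $w=u$. Together with \eqref{STRICT}, it gives $\eta>0$ such that, for large $j$,
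\begin{equation}\label{GAP}
\sup\{E(v):v\notin\ucal,\ v\le g_j\}\le E(u)-\eta.
\end{equation}
Let $0<\epsilon<\eta$, and fix a large $j$ for which also $E(Pf_j)<E(V)+\epsilon$. For large $N$, both $B_N(g_j)$ and $B_N(\nu)$ lie in $B_N(f_j)$. Let $A_N$ be their intersection. By \eqref{CONVEX}, \eqref{BB} and Lemma \ref{DENSITY},
$$\liminf_{N\to\infty}\frac{\log\vol A_N}{Nd_N}\ge E(Pg_j)+E(V)-E(Pf_j)\ge E(u)-\epsilon.$$
By \eqref{GAP} and Lemma \ref{VOLUB}, the sections of $A_N$ with $u_s\notin\ucal$ make up a vanishing fraction of its volume. Since $A_N\subset B_N(\nu)$, Lemma \ref{DENSITY} gives
$$\liminf_{N\to\infty}\frac1{Nd_N}\log\PR_N(u_s\in\ucal)\ge E(u)-E(V)-\epsilon.$$
Letting $\epsilon\to0$ completes the proof that (i) implies (iii).

\subsection{Completion of the proof}

Statement (iii) implies (ii), because $J$ is good and vanishes only at $V$.

Suppose that \eqref{WBM} fails for some $f$. Then for infinitely many $N$ there is a point $x_N$ at which the complex Gaussian variable $s(x_N)$ has variance greater than $e^{Nf(x_N)}$. For these $N$ we have $\PR_N(u_s(x_N)>f(x_N))\ge1/e$. Since $\{v<f\}$ is a neighborhood of $V$, statement (ii) fails. Thus (ii) implies (i).

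The map $u\mapsto\omega_u$ is continuous and onto the closed positive currents in $c_1(L)$, and its fibers are the lines $u+\R$. By the contraction principle \cite[Theorem 4.2.1]{DZ}, $Z_s$ satisfies an LDP with good rate function $\inf_cJ(u+c)$. This infimum is \eqref{RATE}, and it vanishes only at $\omega_V$. It is convex because $E$ is concave. \qed

\section{Negative moments of the resultant}

In this section $X=\CP^n$. Let $\Res(s_0,\dots,s_n)$ be the resultant of $n+1$ forms $s_j=\sum_{|a|=N}c_{j,a}z^a$, normalized by $\Res(z_0^N,\dots,z_n^N)=1$. We recall its basic properties from \cite[Ch.~13]{GKZ}. It is a polynomial with integer coefficients in the $D=(n+1)d_N$ variables $c_{j,a}$, homogeneous of degree $N^n$ in each form. It vanishes exactly when the forms have a common zero, and it is symmetric up to sign. If $s_1,\dots,s_n$ have finitely many common zeros $y$, counted with multiplicity and lifted to $\C^{n+1}$, then the Poisson formula states that
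\begin{equation}\label{POISSON}
\Res(s_0,\dots,s_n)=C\prod_ys_0(y),\qquad C\text{ independent of }s_0.
\end{equation}

\subsection{A monomial with small exponents}

\begin{lem}\label{VERTEX}
There are integer weights $w_{j,a}$ and an integer $W$ such that
$$\Res\big((T^{w_{j,a}}c_{j,a})\big)=T^W\Big(b\prod_{j,a}c_{j,a}^{e_{j,a}}+O(T^{-1})\Big)\qquad(T\to\infty),$$
where $b$ is a nonzero integer and $e_{j,a}\le n!$ for all $j,a$.
\end{lem}

\begin{proof}
For $0\le j\le n$ and $1\le i\le N$, put $\mu_{j,i}=(n+1)i+j$. We call $\{\mu_{j,i}\}_i$ the $j$th family. These integers are distinct, and the families interlace. A word $(r_1,\dots,r_N)\in\{0,\dots,n\}^N$ has type $a$ if each $r$ occurs $a_r$ times. Define
$$w_{j,a}=\max\Big\{\sum_ir_i\mu_{j,i}:\ (r_i)\text{ has type }a\Big\}.$$
Let $T^WR(c)$ be the leading term in $T$ of $\Res(T^wc)$. Thus $R$ is a nonzero polynomial with integer coefficients.

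\smallskip
{\it Step 1: $R$ is a monomial.} Given $T>1$ and $z\in\C^{n+1}\setminus\{0\}$, put $x_r=\log|z_r|/\log T\in[-\infty,\infty)$ and
$$g(\mu)=\max_{0\le r\le n}(x_r+r\mu).$$
This convex piecewise linear function has at most $n$ corners. If $\mu$ is at distance at least $\frac12$ from all corners, then $g$ is affine on $[\mu-\frac12,\mu+\frac12]$. Hence one term in the maximum exceeds all the others by at least $\frac12$ at $\mu$.

Each corner is at distance less than $\frac12$ from at most one integer, and there are $n+1$ families. So some family $j$ stays at distance at least $\frac12$ from all corners. For this $j$, the sum $\sum_i(x_{r_i}+r_i\mu_{j,i})$ is maximized by a unique word, with a gap of at least $\frac12$. Therefore one of the numbers $T^{w_{j,a}}|z^a|$ exceeds all the others by a factor of at least $T^{1/2}$.

Let $c$ range over a compact subset of $(\C^*)^D$, and let $T$ be large. By the preceding paragraph, the forms $\sum_ac_{j,a}T^{w_{j,a}}z^a$ have no common zero, so $\Res(T^wc)\neq0$. By Hurwitz's theorem, $R$ has no zero in $(\C^*)^D$. Hence $R=b\prod c_{j,a}^{e_{j,a}}$ is a monomial.

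\smallskip
{\it Step 2: the exponents.} We treat $j=0$; the argument for the other indices is the same. Take
$$s_0=\sum_ac_aT^{w_{0,a}}z^a,\qquad s_j=\prod_{i=1}^N\Big(\sum_{r=0}^nT^{r\mu_{j,i}}z_r\Big)\quad(1\le j\le n).$$
For $j\geq1$, the coefficient of $z^a$ in $s_j$ is asymptotic to a positive multiple of $T^{w_{j,a}}$. Let $G_T(c)=\Res(s_0,\dots,s_n)$. By Step 1,
\begin{equation}\label{RATIO}
G_T(c)/G_T(1,\dots,1)\to\prod_ac_a^{e_{0,a}}.
\end{equation}

The common zeros of $s_1,\dots,s_n$ are indexed by $\bi=(i_1,\dots,i_n)\in\{1,\dots,N\}^n$. The zero $y_\bi$ is the coefficient vector of the polynomial $\prod_{j=1}^n(\zeta-T^{\mu_{j,i_j}})$ in $\zeta$. Its $r$th coordinate is asymptotic to $\pm T^{x_r}$, where $x_r$ is the sum of the $n-r$ largest numbers $\mu_{j,i_j}$. For these $x_r$ we have $g(\mu)=\sum_j\max(\mu,\mu_{j,i_j})$. At $\mu=\mu_{0,i}$ the maximizing index $r$ is unique, and equals the number of $\mu_{j,i_j}$ below $\mu_{0,i}$.

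Consequently $s_0(y_\bi)$ has a single dominant term. Its index $a(\bi)$ is given by
$$a_r(\bi)=\#\{i:\text{ exactly $r$ of }\mu_{1,i_1},\dots,\mu_{n,i_n}\text{ are less than }\mu_{0,i}\}.$$
By \eqref{POISSON}, the limit in \eqref{RATIO} is $\prod_\bi c_{a(\bi)}$. So $e_{0,a}=\#\{\bi:a(\bi)=a\}$.

The $0$th family cuts $\R$ into $N+1$ intervals, each containing at most one member of each other family. The index $a(\bi)$ determines the interval containing the $r$th smallest of the $\mu_{j,i_j}$, for every $r$. Hence $\bi$ is determined by $a(\bi)$ and by the permutation that sorts the $\mu_{j,i_j}$. This gives $e_{0,a}\le n!$.
\end{proof}

\begin{prop}\label{MOMENT}
If the $c_{j,a}$ are independent standard complex Gaussians, then for all $N\geq1$ and $0<q<1$,
$$\E\,|\Res|^{-2q/n!}\le\Gamma(1-q)^{(n+1)d_N}.$$
\end{prop}

\begin{proof}
The function $R_\lambda(c)=\lambda^W\Res(\lambda^{-w}c)$ is a polynomial in $(\lambda,c)$, homogeneous in $c$. We have $R_1=\Res$, and $R_0$ is the monomial of Lemma \ref{VERTEX}. The Gaussian law is invariant under rotations of the individual coordinates, so the law of $|R_\lambda(c)|$ depends only on $|\lambda|$. Apply Lemma \ref{BERN} to $\Psi=\frac q{n!}\log|R_\lambda|^2$:
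$$\E\,|\Res|^{-2q/n!}\le|b|^{-2q/n!}\prod_{j,a}\Gamma\Big(1-\frac{q\,e_{j,a}}{n!}\Big).$$
Now $|b|\ge1$, $e_{j,a}\le n!$, and $\Gamma$ decreases on $(0,1]$.
\end{proof}

\subsection{The resultant as a mixed energy}

Recall the functions $\tau_j$ and $\tau$ of \eqref{TAU}.

\begin{lem}\label{HEIGHT}
If $\Res(s_0,\dots,s_n)\ne0$, then
$$\la u_{s_0},\dots,u_{s_n}\ra=\frac{\log|\Res(s_0,\dots,s_n)|^2}{N^{n+1}}+(n+1)E(\tau).$$
\end{lem}

\begin{proof}
On the connected open set $\{\Res\ne0\}$, any $n$ of the forms intersect properly. By \eqref{SLOT} and \eqref{POISSON}, the difference of the two sides does not depend on $s_0$. By symmetry it does not depend on any single $s_j$, so it is constant.

Take $s_j=z_j^N$, so that $u_{s_j}=\tau_j$. The measure $\omega_\tau^j\wedge[z_{j+1}=\dots=z_n=0]$ is carried by the torus $|z_0|=\dots=|z_j|$ of that subspace, where $\tau_j=\tau$. By \eqref{SLOT} we may therefore replace $\tau_0,\tau_1,\dots,\tau_n$ by $\tau$, one after another. Hence $\la\tau_0,\dots,\tau_n\ra=(n+1)E(\tau)$, and the constant is zero.
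\end{proof}

The next estimate takes the place of the joint density of zeros used in \cite{ZZ}.

\begin{prop}\label{SUBLEVEL}
For $C,t\in\R$, let $A_N$ be the set of $(s_0,\dots,s_n)\in B_N(C)^{n+1}$ with $\la u_{s_0},\dots,u_{s_n}\ra\le t$. Then
$$\limsup_{N\to\infty}\frac{\log\vol A_N}{Nd_N}\le t.$$
\end{prop}

\begin{proof}
Let $\Leb$ be Lebesgue measure in the monomial coefficients. The ball $B_N(\tau)$ lies between the polydiscs of radii $1/d_N$ and $1$. So \eqref{BB} gives $\vol=e^{Nd_N(E(\tau)+o(1))}\Leb$ on each factor. It suffices to prove the bound $t'=t-(n+1)E(\tau)$ for $\Leb$.

By Parseval's identity on the torus, there is $C'$ such that the coefficient vectors of sections in $B_N(C)$ have norm at most $e^{C'N/2}$. Then $A_N'=e^{-C'N/2}A_N$ lies in a product of unit balls, where the Gaussian density is at least $\pi^{-D}e^{-n-1}$. By Lemma \ref{HEIGHT} and homogeneity,
$$\log|\Res|^2\le N^{n+1}\big(t'-(n+1)C'\big)\quad\text{on }A_N'.$$
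Apply Markov's inequality and Proposition \ref{MOMENT}, and use $Nd_N\sim N^{n+1}/n!$. Undoing the scaling, we get
$$\limsup_{N\to\infty}\frac{\log\Leb A_N}{Nd_N}\le(n+1)C'+q\big(t'-(n+1)C'\big).$$
Let $q\uparrow1$.
\end{proof}

\section{Common zeros: Proof of Theorem \ref{T2}}

In this section $L$ is ample and $\omega>0$. We write $u_\bs=(u_{s_1},\dots,u_{s_k})$.

\subsection{Two lemmas on the mixed energy}

\begin{lem}\label{TELESCOPE}
For each smooth $(n-k,n-k)$ form $\alpha$ there is a constant $C_\alpha$ with the following property. If $f_j\in\hcal$, $s_j\in B_N(f_j)$, and the $s_j$ intersect properly, then
$$\Big|\int\alpha\wedge\big(Z_\bs-\omega_{f_1}\wedge\dots\wedge\omega_{f_k}\big)\Big|\le C_\alpha\big(H(f_1,\dots,f_k)-H(u_\bs)\big).$$
\end{lem}

\begin{proof}
For $\phi_j\in\hcal$ with $\phi_j\le f_j$, the form
$$\Theta=\sum_{j=1}^k(f_j-\phi_j)\,\omega_{\phi_1}\wedge\dots\wedge\omega_{\phi_{j-1}}\wedge\omega_{f_{j+1}}\wedge\dots\wedge\omega_{f_k}$$
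is positive, and $dd^c\Theta=\bigwedge_j\omega_{f_j}-\bigwedge_j\omega_{\phi_j}$. By \eqref{SLOT}, its mass $\int\Theta\wedge\omega^{n-k+1}$ is $\mathsf v\,(H(f_1,\dots,f_k)-H(\phi_1,\dots,\phi_k))$. Moving $dd^c$ onto $\alpha$ proves the inequality with $\phi_j$ in place of $u_{s_j}$. Now replace $f_j$ by $f_j+\epsilon$, let $\phi_j\downarrow u_{s_j}$, and let $\epsilon\to0$.
\end{proof}

For $\phi\in\hcal$, define the ellipsoid
$$D_N(\phi)=\Big\{s:\int|s|^2_{h^N}e^{-N\phi}\omega^n\le N^{-2n}\Big\}.$$

\begin{lem}\label{ELLIPSOID}
For large $N$ we have $D_N(\phi)\subset B_N(\phi)$, and
$$\log\vol D_N(\phi)=Nd_N(E(\phi)+o(1)).$$
There is a sequence $\epsilon_N\to0$, depending only on $\phi$, such that for $s$ uniformly distributed in $D_N(\phi)$,
$$\E\,\la u_s,\bg\ra\ge\la\phi,\bg\ra-\epsilon_N\qquad\text{for all }\bg\in\PSH^n.$$
\end{lem}

\begin{proof}
The Bergman density $b_N(x)$ of this $L^2$ norm lies between two positive multiples of $N^n$, uniformly on $X$ \cite{Z1}. Hence $D_N(\phi)\subset B_N(\phi)\subset\sqrt{\mathsf v}\,N^nD_N(\phi)$ for large $N$, and \eqref{BB} gives the volume.

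For $c$ uniform in the unit ball of $\C^d$, $\E\log|c_1|^2=-\sum_{i\le d}1/i$. Therefore
$$\E\,u_s(x)=\phi(x)+\frac1N\Big(\log\frac{b_N(x)}{N^{2n}}-\sum_{i\le d_N}\frac1i\Big)\ge\phi(x)-\epsilon_N,$$
with $\epsilon_N=O(\log N/N)$. By \eqref{SLOT}, this proves the last assertion for smooth $\bg$. The general case follows by monotone convergence.
\end{proof}

\subsection{Proof of the upper bound}

\begin{prop}\label{LOWTAIL}
Let $\phi\in\hcal$ satisfy $\phi\le Q$ on $K$, and let $\epsilon>0$. There is $\delta>0$ such that, for large $N$,
$$\PR_N\big(H(u_\bs)\le H(\phi^{[k]})-\epsilon\big)\le e^{-\delta N^{n+1}}.$$
\end{prop}

\begin{proof}
We compare each $s_j$ with a fixed section multiplied by a random polynomial of small degree, pulled back from $\CP^n$.

\smallskip
{\it Step 1: pulled back polynomials.} Choose $M$ and sections $\sigma_0,\dots,\sigma_n$ of $L^M$ with no common zero. Scale them so that
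$$\rho:=\frac1M\log\sum_i|\sigma_i|^2_{h^M}\le\min(\phi,0).$$
They define a finite map $\pi:X\to\CP^n$ with $\pi^*\omega_{FS}=M\omega_\rho$. For $\omega_{FS}$-psh functions $v_j$,
\begin{equation}\label{PULL}
\Big\la\rho+\frac{v_0\circ\pi}M,\dots,\rho+\frac{v_n\circ\pi}M\Big\ra_X=\la\rho^{[n+1]}\ra_X+\frac1M\la v_0,\dots,v_n\ra_{\CP^n}.
\end{equation}
For smooth $v_j$ this follows from \eqref{SLOT}, changing one variable at a time. The general case follows by decreasing limits.

Fix $0<\eta<\frac12$, and put $m=\lfloor\eta N/M\rfloor$ and $\eta_N=Mm/N$. Let $b_1,\dots,b_{n+1}$ be independent forms of degree $m$ on $\C^{n+1}$, with standard Gaussian coefficient vectors $c_1,\dots,c_{n+1}$ in the monomial basis. The section $b_j(\sigma)$ of $L^{Mm}$ satisfies $|b_j(\sigma)|^2\le|c_j|^2e^{Mm\rho}$. Hence
$$w_j:=u_{b_j(\sigma)}-\frac{\log|c_j|^2}{Mm}\le\rho.$$
By \eqref{PULL} and Lemma \ref{HEIGHT}, almost surely
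\begin{equation}\label{WRES}
\la w_1,\dots,w_{n+1}\ra=C_0+\frac1{Mm^{n+1}}\log\frac{|\Res(b_1,\dots,b_{n+1})|^2}{\prod_j|c_j|^{2m^n}},
\end{equation}
where $C_0$ does not depend on $N$ or $\eta$.

\smallskip
{\it Step 2: replacing one section.} Fix $\beta>0$ and $\bg\in\PSH^n$. By Lemma \ref{ELLIPSOID} there is $p\in B_{N-Mm}(\phi)$ with $\la u_p,\bg\ra\ge\la\phi,\bg\ra-\epsilon_N'$, where $\epsilon_N'\to0$ does not depend on $\bg$. On $K$ we have $|p\,b_j(\sigma)|^2\le|c_j|^2e^{NQ}$. So the linear map $A:c_j\mapsto p\,b_j(\sigma)$ into $H^0(X,L^N)$ has norm at most one.

The Gaussian section $s$ therefore has the law of $Ac_j+s'$, where $s'$ is an independent Gaussian section with covariance $1-AA^*$. Apply Lemma \ref{BERN} to $\Psi=\beta\la u_{Ac_j+\lambda s'},\bg\ra$, viewed as a function of $\lambda$ and of all the Gaussian coordinates. Since
$$u_{Ac_j}=(1-\eta_N)u_p+\eta_Nw_j+\tfrac1N\log|c_j|^2,$$
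we obtain, with $v_j=(1-\eta_N)\phi+\eta_Nw_j$,
\begin{equation}\label{REPLACE}
\E\,e^{-\beta\la u_s,\bg\ra}\le e^{\beta\epsilon_N'}\,\E\Big[|c_j|^{-2\beta/N}e^{-\beta\la v_j,\bg\ra}\Big].
\end{equation}
The section $p$ depended on $\bg$, but it no longer appears in \eqref{REPLACE}. If $\la\phi,\bg\ra=-\infty$, the inequality is trivial.

\smallskip
{\it Step 3: the exponential moment.} Apply \eqref{REPLACE} to $s_1,\dots,s_k$ in turn, each time conditioning on the other variables. This gives
$$\E\,e^{-\beta H(u_\bs)}\le e^{k\beta\epsilon_N'}\,\E\Big[e^{-\beta H(v_1,\dots,v_k)}\prod_{j\le k}|c_j|^{-2\beta/N}\Big].$$
Expand $H(v_1,\dots,v_k)$ using that it is affine in each variable. Since $w_j\le\min(\phi,0)$, every term containing some $w_j$ is at least $\la w_1,\dots,w_{n+1}\ra$. Thus
$$H(v_1,\dots,v_k)\ge(1-\theta)H(\phi^{[k]})+\theta\la w_1,\dots,w_{n+1}\ra,$$
where $\theta=1-(1-\eta_N)^k$ satisfies $\eta_N\le\theta\le k\eta$.

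Put $\kappa=1/(4\,n!)$ and choose $\beta=\kappa Mm^{n+1}/\theta$. Then $\beta$ is at least a positive constant times $N^{n+1}$, and $\beta/N\le\kappa m^n$. By \eqref{WRES},
$$\E\,e^{-\beta H(u_\bs)}\le e^{k\beta\epsilon'_N-\beta(1-\theta)H(\phi^{[k]})-\beta\theta C_0}\;\E\Big[|\Res|^{-2\kappa}\prod_{j=1}^{n+1}|c_j|^{2e_j}\Big],$$
with exponents $0\le e_j\le\kappa m^n$. By the Schwarz inequality and Proposition \ref{MOMENT} with $q=\frac12$, the last expectation is at most $e^{O(m^n\log m)}=e^{o(\beta)}$. Markov's inequality now bounds the probability in the statement by
$$\exp\Big(-\beta\big(\epsilon-k\eta\,|H(\phi^{[k]})-C_0|-o(1)\big)\Big).$$
Take $\eta$ small enough.
\end{proof}

We can now prove Theorem \ref{T2}(a). Consider the family of $\phi\in\hcal$ with $\phi<Q$ on $K$. It is directed upward, by regularized maxima. By smooth approximation and Dini's theorem on $K$, its supremum is the one appearing in the definition of $V$. By Choquet's lemma, it contains a sequence increasing to $V$ almost everywhere.

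Given a test form $\alpha$ and $\epsilon>0$, we may therefore choose $\phi$ in this family with $H(\phi^{[k]})>H(V^{[k]})-\epsilon$. We may also choose $f\in\hcal$ with $f>V$ and
$$H(f^{[k]})<H(V^{[k]})+\epsilon,\qquad\Big|\int\alpha\wedge(\omega_f^k-\omega_V^k)\Big|<\epsilon.$$
By \eqref{TAIL} and Proposition \ref{LOWTAIL}, outside an event of probability $2e^{-\delta N^{n+1}}$ all $s_j$ lie in $B_N(f)$ and $H(u_\bs)\ge H(f^{[k]})-3\epsilon$. Lemma \ref{TELESCOPE} then gives
$$\Big|\int\alpha\wedge(Z_\bs-\omega_V^k)\Big|\le(3C_\alpha+1)\epsilon.$$
Every neighborhood of $\omega_V^k$ contains one defined by finitely many test forms, so (a) follows.

\subsection{Proof of the lower bound}

By uniform approximation from below, we may assume that $\phi_j\in\hcal$ in Theorem \ref{T2}(b). Let the $s_j$ be independent and uniformly distributed in $D_N(\phi_j)$. Applying Lemma \ref{ELLIPSOID} to each in turn, we see that the nonnegative variable $H(\phi_1,\dots,\phi_k)-H(u_\bs)$ has mean tending to zero. By Lemma \ref{TELESCOPE}, $Z_\bs\to\omega_{\phi_1}\wedge\dots\wedge\omega_{\phi_k}$ in probability.

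Hence, for large $N$, the systems with $Z_\bs\in\ucal$ fill at least half the volume of $\prod_jD_N(\phi_j)$. That volume is $\exp Nd_N(\sum_jE(\phi_j)+o(1))$. Since $D_N(\phi_j)\subset B_N(\phi_j)\subset B_N(\nu)$, Lemma \ref{DENSITY} completes the proof. \qed

\section{Projective space: Proof of Theorem \ref{T3}}

Suppose that $u_1,\dots,u_k$ are bounded, or are potentials of properly intersecting sections. Applying \eqref{SLOT} $l$ times gives, for $\psi\in\hcal$,
\begin{equation}\label{LAMBDA}
\la u_1,\dots,u_k,\psi^{[l]}\ra=H(u_1,\dots,u_k)+\Lambda(\omega_{u_1}\wedge\dots\wedge\omega_{u_k},\psi).
\end{equation}

\subsection{Proof of the upper bound}

The closed positive $(k,k)$ currents of mass one form a compact space. So it suffices to show that whenever $I_k(S)>r$, there is a neighborhood $\ucal$ of $S$ with
$$\limsup_{N\to\infty}\frac1{Nd_N}\log\PR_N(Z_\bs\in\ucal)\le-r.$$
By \eqref{IK} and continuity along decreasing sequences, we can choose $\psi,\chi,f\in\hcal$, with $f>V$, such that
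$$\Lambda(S,\psi)-\Lambda(S,\chi)+\la f^{[k]},\chi^{[l]}\ra<t:=kE(V)+lE(\psi)-r.$$
Let $\ucal$ be the open set of currents satisfying this strict inequality in place of $S$. Let $A_N$ be the set of properly intersecting $\bs\in B_N(f)^k$ with $Z_\bs\in\ucal$. If $\bs\in A_N$ and $\bs'\in B_N(\psi)^l$, then monotonicity and \eqref{LAMBDA} give
$$\la u_\bs,u_{\bs'}\ra\le\la u_\bs,\psi^{[l]}\ra=\la u_\bs,\chi^{[l]}\ra+\Lambda(Z_\bs,\psi)-\Lambda(Z_\bs,\chi)<t.$$
Apply Proposition \ref{SUBLEVEL} to $A_N\times B_N(\psi)^l$, and use \eqref{BB}. We obtain
$$\limsup_{N\to\infty}\frac{\log\vol A_N}{Nd_N}\le t-lE(\psi)=kE(V)-r.$$
Lemma \ref{DENSITY}, including \eqref{TAIL}, turns this into the required bound. This proves (a).

\subsection{The case of equality}

Let $\phi$ be as in (b), with $\phi=V$ on the subspace $\Pi$. Then $\phi\le V$ and $\sup_X(\phi-V)=0$, so $I(\omega_\phi)=E(V)-E(\phi)$. By part (a) and Theorem \ref{T2}(b), it remains only to prove that $I_k(\omega_\phi^k)\ge k(E(V)-E(\phi))$. By \eqref{LAMBDA},
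\begin{align*}
I_k(\omega_\phi^k)=kE(V)&+\sup_\psi\big\{lE(\psi)-\la\phi^{[k]},\psi^{[l]}\ra\big\}\\
&-\inf_\chi\big\{\la V^{[k]},\chi^{[l]}\ra-\la\phi^{[k]},\chi^{[l]}\ra\big\}.
\end{align*}
Letting $\psi\downarrow\phi$ shows that the supremum is at least $-kE(\phi)$. We claim that the infimum is zero.

Choose unitary coordinates $z=(z',z'')\in\C^k\times\C^l$ with $\Pi=\{z''=0\}$, and put
$$\chi_\epsilon=\log\frac{\epsilon|z'|^2+|z''|^2}{|z|^2}\in\hcal.$$
As $\epsilon\to0$, $\omega_{\chi_\epsilon}^l$ tends to $(dd^c\log|z''|^2)^l=0$ locally uniformly off $\Pi$. Let $f,g\in\hcal$ satisfy $g\le\phi\le V\le f$. By monotonicity and \eqref{SLOT},
$$0\le\la V^{[k]},\chi_\epsilon^{[l]}\ra-\la\phi^{[k]},\chi_\epsilon^{[l]}\ra\le\sum_{j=0}^{k-1}\int(f-g)\;\omega_f^j\wedge\omega_g^{k-1-j}\wedge\omega_{\chi_\epsilon}^l.$$
The $k$ probability measures on the right concentrate on $\Pi$ as $\epsilon\to0$. So the infimum is at most $k\sup_\Pi(f-g)$.

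Let $g\to\phi$ uniformly and $f\downarrow V$. On $\Pi$ the function $V=\phi$ is continuous, so $f\to\phi$ uniformly there by Dini's theorem. Hence the infimum is zero, which proves (b). \qed

\end{document}
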